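# Pro-Chern–Schwartz–MacPherson classes in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, Aluffi constructed a Chern class transformation with values in proChow groups that is natural for arbitrary morphisms. We construct one in characteristic $p$, without resolution of singularities. It is integral in dimension zero and defined modulo $p-1$ in positive dimensions, and this modulus is optimal. On the way we prove Saito's push-forward conjecture for characteristic cycles with integer coefficients, for projective morphisms over an algebraically closed field.

## 1. Introduction

Varieties are reduced separated schemes of finite type over an algebraically closed field $k$. Smooth varieties are equidimensional. A morphism to $Y$ is *projective* if it factors through a closed immersion into some $\mathbb P^n\times Y$.

### 1.1. Known results

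The proChow group is $\widehat A_*X=\varprojlim A_*Z$, the limit over all maps from $X$ to complete varieties $Z$. It is covariant for all morphisms. In characteristic zero, Aluffi [A1, Théorème 3.3], [A2] proved that the classes $c(\Omega^1_{\overline U}(\log D)^\vee)\cap[\overline U]$ of good compactifications are compatible and additive. They define a natural transformation from constructible functions to $\widehat A_*$ which extends MacPherson's.

In characteristic $p$, constructible functions do not form a functor, as the Artin–Schreier cover of $\mathbb A^1$ shows. Their replacement is the Grothendieck group of constructible étale sheaves. The best results known to me are the following.

* Jin, Sun and Yang [JSY] construct the zero-dimensional part of the transformation after inverting $p$.
* Using Beilinson's singular support $SS$ [Be], Saito [S1] defines the characteristic cycle $CC$ and a total characteristic class $cc_X(\mathcal F)\in A_*X$. This class does **not** commute with proper push-forward [S1, Example 6.10].
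* Saito conjectured a push-forward formula for $CC$ [S2, Conjecture 1], which implies naturality of the zero-dimensional part of $cc$. The formula is known under a dimension hypothesis ([S3], extended in [SXY]), and in general after inverting $p$ (Abe [Ab]). The zero-dimensional consequence is known for smooth projective varieties over finite fields [UYZ].

None of these gives naturality for all morphisms in any positive dimension.

### 1.2. New results

From now on $\operatorname{char}k=p>0$. Let $\Lambda$ be a finite field of characteristic different from $p$, and put
$$e=[\Lambda(\mu_p):\Lambda].$$
Thus $e$ divides $p-1$. **We have $e=p-1$ when $\Lambda=\mathbb F_\ell$ and the prime $\ell$ is a primitive root modulo $p$.** Put
$$A^{(e)}_*X=A_0X\oplus\bigoplus_{i>0}A_iX/eA_iX,\qquad \widehat A^{(e)}_*X=\varprojlim_{X\to Z}A^{(e)}_*Z .$$
Let $K(X)$ be the Grothendieck group of $D^b_c(X,\Lambda)$. Constructible functions embed in $K(X)$ by $1_W\mapsto[\Lambda_W]$.

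**Theorem A.** *There are homomorphisms $\{-\}:K(X)\to\widehat A^{(e)}_*X$, for all varieties $X$, with the following properties. Write $\{X\}=\{1_X\}$.*

1. *For every morphism $f$, we have $f_*\{\mathcal F\}=\{Rf_!\mathcal F\}$.*
2. *Let $\overline U$ be smooth and complete, and let $D=\overline U\setminus U$ be a simple normal crossings divisor, possibly empty. The component of $\{U\}$ in $\overline U$ is the image of $c(\Omega^1_{\overline U}(\log D)^\vee)\cap[\overline U]$.*
3. *If $\alpha=\sum m_W1_W$ with $i_W:W\to X$ locally closed, then $\{\alpha\}=\sum m_W\,i_{W*}\{W\}$.*
4. *Suppose also that the sheaves $R^j(f|_W)_!\Lambda$ are lisse, with monodromy of order prime to $p$, on the strata of some stratification. Then $f_*\{\alpha\}=\{f_*\alpha\}$, where $f_*\alpha$ is defined by fibrewise Euler characteristics.*

In characteristic zero the same statement, with no reduction of coefficients, is Aluffi's theorem.

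**The modulus $p-1$ is optimal.** Fix $i>0$. Suppose a natural transformation $K(X)\to A_iX/d$ on projective varieties satisfies (2). On $X=\mathbb P^1\times\mathbb P^{i-1}$, take $f=\mathrm{Frobenius}\times\mathrm{id}$. Then $Rf_*\Lambda=\Lambda$ and $f_*[X]=p[X]$, so $d$ divides $p-1$. This argument applies to every theory invariant under universal homeomorphisms. We make no claim about theories without that invariance.

Theorem A follows from the next two results.

**Theorem B.** *Let $f:X\to Y$ be projective, with $Y$ a closed subvariety of a smooth variety. Then $f_*cc_X(\mathcal F)=cc_Y(Rf_*\mathcal F)$ in $A^{(e)}_*Y$.*

For a proper map $f$ of smooth varieties, the correspondence $T^*X\leftarrow X\times_YT^*Y\to T^*Y$ defines an operation $f_\circ$ on closed sets. By Gysin pull-back and push-forward it also defines an operation $f_!$ on cycles. The group $\mu_e\subset\mathbb F_p^\times$ acts on cotangent bundles by scaling. We use the equivariant Chow groups of [EG].

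**Theorem C.** *Let $f:X\to Y$ be a projective morphism of smooth varieties, $m=\dim Y$ and $S=f_\circ SS(\mathcal F)$. The equality*
$$CC(Rf_*\mathcal F)=f_!\,CC(\mathcal F)$$
*holds* (a) *in $A_m(S)$, and* (b) *in $A_m^{\mu_e}(S)[1/p]$.*

Part (a) removes the $p$-torsion ambiguity from Abe's theorem in this setting. Part (b) is what gives the classes of positive dimension.

### 1.3. Method

Following Laumon [La] and Abe [Ab], we measure characteristic cycles by nearby cycles of Artin–Schreier twists. On $\mathbb P^n\times Y$ we let the twist oscillate at different rates in the two factors. This produces *weighted characteristic cycles*, which interpolate between the two sides of Theorem C through finitely many explicit rational equivalences. Galois conjugation of the additive character makes them all $\mu_e$-invariant.

The test complexes in §3 are modelled on Kashiwara and Schapira's $\mu hom$ [KS]; compare [S4].

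## 2. Preliminaries

We extend coefficients to $\Lambda'=\Lambda(\mu_p)$, which does not change $SS$ or $CC$. Fix a nontrivial character of $\mathbb F_p$, and let $\mathcal L(\varphi)$ be the Artin–Schreier sheaf of a function $\varphi$. The letter $\Omega$ denotes an algebraically closed extension of $k$.

For a complex $\mathcal G$ with finite support, put $\langle\mathcal G\rangle=\sum_z\chi(\mathcal G_z)[z]$. If $\omega$ is a section of a vector bundle of rank $r$ and $Z$ is an $r$-cycle on the bundle, $Z\cdot\omega$ denotes their intersection, viewed on the base.

### 2.1. Cited results

We write ULA for "universally locally acyclic". For maps of finite type between noetherian schemes, local acyclicity implies ULA (Gabber, [LZ, Corollary 6.6]).

**(N1)** Let $O\supset k$ be a valuation ring with algebraically closed fraction field. On a separated $O$-scheme of finite presentation, a constructible complex on the generic fibre has a unique ULA extension, namely $Rj_*$ [HS, Theorem 1.7]. We denote its special fibre by $\Psi_O$.

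Consequently $\Psi_O$ commutes with extension of valued fields, proper push-forward, smooth pull-back, external products and tensoring with lisse sheaves. For a composite valuation it is the composite functor. On complexes with finite support it induces specialization of zero-cycles. For a discrete valuation ring $R$, we write $\Psi$ for the usual geometric nearby cycles.

**(N2)** Let $\rho$ be a morphism of schemes of finite type over $R=\Omega[[\pi]]$, and let $\mathcal G$ be ULA relative to $\rho$, with special fibre $\mathcal G_0$. Then
$$\Psi(\mathcal G\otimes\rho^*\mathcal H)=\mathcal G_0\otimes\rho^*\Psi\mathcal H$$
[De, Appendice, 2.10].

**(N3)** The extension by zero of $\mathcal L(tz)$ to $\mathbb P^1_t\times\mathbb A^1_z$ is ULA over $\mathbb P^1_t$ [La, 1.3.1.2].

Hence $\Psi\mathcal L(z/s)=0$ for $0\ne s\in\pi R$. Moreover, $\Psi$ commutes with the Fourier transform on a trivial vector bundle. To see this, treat one variable at a time, compactify it, and apply (N2) and proper push-forward.

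**(N4)** Let $B$ be an integral $\Omega$-variety and $\mathcal G$ a constructible complex on $U_{\Omega(B)}$, where $U$ is an $\Omega$-variety. A *place* will mean a valuation ring $O\supset\Omega$ of $\overline{\Omega(B)}$, with residue field $\Omega$, having a centre on $B$. *There is a normal modification $B'\to B$ such that the function $z\mapsto\chi((\Psi_O\mathcal G)_z)$ depends only on the centre of $O$ on $B'$.*

Indeed, extend $\mathcal G$ to $U\times B$. By Orgogozo [Or, Théorème 2.1], its nearby cycles over a suitable modification $B'$ commute with every base change. If $O$ has centre $c$, the stalk is therefore
$$R\Gamma\big((U\times B')_{(z,c)}\times_{B'_{(c)}}\bar\eta,\ \mathcal G\big).$$
We may take $B'$ normal. Then $B'_{(c)}$ is integral, so the choice of its geometric generic point $\bar\eta$ is immaterial.

**(N5)** On a smooth variety $M$, the set $SS(\mathcal F)$ has pure dimension $\dim M$, and $SS(\mathcal F)$-transversal test pairs are locally acyclic [Be]. The cycle $CC(\mathcal F)$ is integral and supported on $SS(\mathcal F)$. At an isolated point $z$ of $df^{-1}SS(\mathcal F)$ it satisfies the Milnor formula
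$$(CC(\mathcal F)\cdot df)_z=-\operatorname{dimtot}\phi_z(\mathcal F,f).$$
It commutes with push-forward by closed immersions. If $M$ is projective, its intersection with the zero section has degree $\chi(M,\mathcal F)$. See [S1, 5.9, 5.13, 5.18, 7.13].

### 2.2. Two lemmas on Artin–Schreier twists

The first lemma is a known consequence of Laumon's work, also used in [Ab].

**Lemma 2.1.** *Let $f$ be a function on a smooth $\Omega$-variety. Over $\Omega[[s]]$, the complex $\Psi(\mathcal F\otimes\mathcal L(f/s))$ is supported on $df^{-1}SS(\mathcal F)$. At an isolated point $z$ of this set, its Euler characteristic is $(CC(\mathcal F)\cdot df)_z$.*

*Proof.* The first assertion follows from (N5), (N2) and (N3).

For the second, assume $f(z)=0$. Let $\mathcal M=Rf_{(z)*}\mathcal F$ on the strict localization $\mathbb A^1_{(0)}$, with coordinate $x$. Nearby cycles over a smooth curve commute with every base change [Or]. So the stalk in question is $\Psi(\mathcal M\otimes\mathcal L(x/s))_0$.

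Its Euler characteristic is additive in $\mathcal M$. A skyscraper sheaf contributes its rank. The extension by zero of a Galois representation $V$ contributes $-(\dim V+\operatorname{Sw}V)$, by the rank formula for the local Fourier transform [La, 2.4.2.2, 2.4.3(i)]. That formula passes to finite coefficients by Brauer lifting. The total is $-\operatorname{dimtot}\phi_z(\mathcal F,f)$, and (N5) applies. ∎

**Lemma 2.2.** *Let $T$ be a variety over an algebraically closed field $\Omega_0\supset k$. Let $f\in\mathcal O(T)$, $w\ge1$ and $\mathcal A\in D^b_c(T_{\Omega_0((s))})$. If $c$ is transcendental over $\Omega_0$, then $f$ takes finitely many values on the support of $\Psi(\mathcal A\otimes\mathcal L(cf/s^w))$.*

*Proof.* Work over $R=\Omega[[s]]$, where $\Omega=\overline{\Omega_0(c)}$. The group $\operatorname{Aut}(\Omega/\Omega_0)$ is transitive on the infinite set $\Omega\setminus\Omega_0$. So it suffices to prove the conclusion for all but finitely many $c\in\Omega$.

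We localize as in [De, §3]. Let $R'$ be the strict henselization of $\mathbb A^1_R=\operatorname{Spec}R[x]$ at the generic point of the special fibre. The field $L=R'\otimes_R\overline{\Omega((s))}$ is henselian, with divisible value group and residue field $\Omega(x)^{\rm sep}$. Its absolute Galois group $P$ is therefore a pro-$p$ group.

Let $\Psi'$ denote nearby cycles over $R'$, formed using $f:T_R\to\mathbb A^1_R$. At a geometric point $z$ above the generic point of $\mathbb A^1_\Omega$, Hochschild–Serre gives
$$\Psi(\mathcal A\otimes\mathcal L(cf/s^w))_z=\big((\Psi'\mathcal A)_z\otimes\chi_c\big)^P,$$
where $\chi_c$ is the character of $\mathcal L(cx/s^w)$.

The characters $\chi_c$ are pairwise distinct. Indeed, suppose $\gamma^p-\gamma=cx/s^w$ with $\gamma\in L$ and $c\ne0$. Then the residue of $\gamma s^{w/p}$ is a $p$-th root of $cx$ in $\Omega(x)^{\rm sep}$, which is impossible.

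Since $\Psi'\mathcal A$ is constructible, only finitely many characters of $P$ occur in its stalks. So for all but finitely many $c$, the displayed stalk vanishes for every such $z$. Constructibility of $\Psi$ finishes the proof. ∎

### 2.3. Generic sections

Let $J$ be a finite-dimensional vector space mapping linearly to the sections of a vector bundle $E$ of rank $r$. Call $J$ *rich* if its members take arbitrarily prescribed values at any one or two distinct points. A *generic* member is a geometric generic point of $J$.

**Lemma 2.3.** *Let $J$ be rich, $\sigma$ generic, and $\Gamma\subset E$ an irreducible subvariety of dimension $d$. Then $\sigma^{-1}\Gamma$ is empty if $d<r$, and is nonempty of dimension $d-r$ otherwise.*

*If $d=r$, then $\Gamma\cdot\sigma$ is a power of $p$ times one Galois orbit over $k(J)$, and distinct $\Gamma$ give disjoint orbits. In particular, $Z\mapsto Z\cdot\sigma$ is injective on $r$-cycles.*

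*Proof.* The incidence variety $I=\{(z,\sigma):\sigma(z)\in\Gamma\}$ is an affine bundle over $\Gamma$. So it is integral of dimension $\dim J+d-r$. By richness, the complement of the diagonal in $I\times_JI$ has dimension at most $\dim I+d-r$.

Suppose $d\ge r$ and $I\to J$ is not dominant. Then its nonempty fibres have dimension greater than $d-r$, which contradicts this bound. This proves the first assertion. The others follow because $I$ is integral and $\sigma$ misses subvarieties of dimension less than $r$. ∎

Now let $M=X\times Y$, with $X$ and $Y$ smooth of dimensions $n$ and $m$, and put $N=n+m$. Let $q$ denote projection to $T^*Y$. An irreducible subvariety $\Gamma\subset T^*M$ is *essential* if $\dim q(\Gamma)\ge m$. A cycle is essential if all its components are.

A *chart* consists of affine open sets $Y_0\subset Y$ and $U\subset X\times Y_0$. On a chart we use finite-dimensional spaces $J=J_Y\times J_X$ of pairs $(g,h)$, with $g\in\mathcal O(Y_0)$ and $h\in\mathcal O(U)$. We require the sections $dg$, and the sections $d_Xh$, to form rich families. Polynomials of degree at most three in affine coordinates will do. Put
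$$\omega=(d_Xh,\ dg).$$

For generic $g$, defined over $\Omega_1=\overline{k(J_Y)}$, the map $dg:(Y_0)_{\Omega_1}\to T^*Y$ is flat, because $Y_0\times J_Y\to T^*Y$ is smooth. Write $Z_g$ for the resulting flat pull-back of a cycle $Z$ on a variety over $T^*Y$. Then $Z\cdot\omega=Z_g\cdot d_Xh$.

Apply Lemma 2.3 first to $\overline{q(\Gamma)}$ and $g$, and then over $\Omega_1$ to $\Gamma_g$ and $h$. The incidence variety is again an affine bundle over $\Gamma$. We obtain:

**Lemma 2.4.** *For generic $(g,h)$, the section $\omega$ misses every inessential subvariety of $T^*U$ defined over $k$. For essential subvarieties, all conclusions of Lemma 2.3 hold with $r=N$.* ∎

## 3. Weighted singular supports

Fix integers $a>b\ge1$. Let $R=\Omega[[\pi]]$, with fraction field $K$, and let $0\neq s\in\pi R$. A *phase* on a chart is a function
$$\varphi=g/s^a+h/s^b,\qquad g\in\mathcal O(Y_0)\otimes_kR,\quad h\in\mathcal O(U)\otimes_kR.$$
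Let $\omega_\varphi$ be the reduction of $(d_Xh,dg)$ modulo $\pi$. A closed set $\Sigma\subset T^*M$ *controls* $\mathcal F$ if
$$\operatorname{supp}\Psi(\mathcal F\otimes\mathcal L(\varphi))\subset\omega_\varphi^{-1}\Sigma$$
for all $\Omega$, all $s$ and all phases.

**Proposition 3.1.** *Every $\mathcal F\in D^b_c(M)$ is controlled by a closed set $\Sigma$ whose essential components have dimension at most $N$. One can choose $\Sigma$ so that its product $\Sigma\times0$ with the zero section of $T^*\mathbb A^1$ controls $\mathcal F\boxtimes\Lambda$ on $M\times\mathbb A^1$, whether $\mathbb A^1$ is attached to $X$ or to $Y$.*

*Proof.* **Reduction to affine space.** Taking the union of the closures over a finite cover, we may assume that $X$ and $Y$ are affine. Embed each in an affine space, and suppose $\Sigma'$ works for the direct image of $\mathcal F$. Let $\Sigma$ consist of the covectors on $M$ all of whose lifts lie in $\Sigma'$.

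This set is closed. It satisfies the dimension bound, because the preimage of an essential subvariety is essential. Locally a phase extends to the ambient space. By adding equations of $X$ to $h$ and equations of $Y$ to $g$, we can realize every lift of $\omega_\varphi(z)$. So $\Sigma$ controls $\mathcal F$, and likewise $\Sigma\times0$ controls $\mathcal F\boxtimes\Lambda$.

We may thus assume $M=V=\mathbb A^N$. Give the coordinate $z_i$ the weight $w_i=b$ if it belongs to $X$, and $w_i=a$ if it belongs to $Y$. For $\zeta\in V^\vee$, put $[\zeta,z]=\sum\zeta_iz_i/s^{w_i}$. We allow $\mathcal F$ to depend on $s$, that is, to be a complex on $V\times\mathbb G_m$.

Consider all *test complexes*
$$\mathcal W=\Psi\big(\mathcal F(z)\otimes\mathcal B(\zeta,u)\otimes\mathcal L([\zeta,z])\big)\quad\text{on }(V\times V^\vee\times P)_\Omega .$$
Here $\Omega$ and $s$ are arbitrary, $P$ is any affine space with coordinates $u$, and $\mathcal B\in D^b_c((V^\vee\times P)_K)$. Let $\Sigma(\mathcal F)\subset V\times V^\vee$ be the closure of the union of the images of their supports.

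**Step 1: twisting translates supports.** By Fourier inversion, $\mathcal B$ is the transform of some $\mathcal G(z',u)$ with kernel $\mathcal L(-[\zeta,z'])$. Substitute $z'=z+s^wv$, meaning $z'_i=z_i+s^{w_i}v_i$. Then (N3) gives
$$\mathcal W=\mathcal W(\mathcal F,\mathcal G):=\mathrm{FT}_v\,\Psi\big(\mathcal F(z)\otimes\mathcal G(z+s^wv,u)\big),$$
where $\mathrm{FT}_v$ has kernel $\mathcal L(-\zeta\cdot v)$.

Let $\varphi$ be a phase on $U$. By Taylor expansion, $\varphi(z+s^wv)-\varphi(z)$ is regular near the special fibre of $(U\times V)_R$, with reduction $\omega_\varphi(z)\cdot v$. Its Artin–Schreier sheaf is lisse there. Hence, over $U$,
$$\operatorname{supp}\mathcal W\big(\mathcal F\otimes\mathcal L(\varphi),\,\mathcal G\otimes\mathcal L(-\varphi)\big)=\operatorname{supp}\mathcal W(\mathcal F,\mathcal G)-\omega_\varphi. \tag{1}$$

Take $P$ to be a point and $\mathcal G=\mathcal L(\varphi)$, extended by zero. The left side becomes $\operatorname{supp}\Psi(\mathcal F\otimes\mathcal L(\varphi))\times\{0\}$. So $\Sigma(\mathcal F)$ controls $\mathcal F$.

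If $g$ and $h$ are polynomials over $k$, then (1) also gives
$$\Sigma(\mathcal F\otimes\mathcal L(\varphi))=\Sigma(\mathcal F)-\omega_\varphi. \tag{2}$$

**Step 2: the map $\Sigma(\mathcal F)\to V^\vee$ has finite generic fibre.** Let $B=V^\vee\times\mathbb A^1_s$, and let $\beta$ be the generic point of the divisor $s=0$. Let $\mathcal H$ be the extension by zero of $\mathcal F\otimes\mathcal L([\zeta,z])$ to $V\times B$.

Apply Lemma 2.2 with $f=z_i$ and $c=\zeta_i$, for each $i$. It shows that the nearby cycles of $\mathcal H$ over $\mathcal O_{B,\beta}$ are supported over a finite closed set $T\subset V\times\beta$. Away from $T$, both $\mathcal H$ and its nearby cycles vanish on the special fibre. So there $\mathcal H$ is locally acyclic, hence ULA, over $\mathcal O_{B,\beta}$.

The ULA property spreads out [HS, Proposition 1.8]. Thus $\mathcal H$ is ULA on $(V\times B^\circ)\setminus\overline T$ over some open neighbourhood $B^\circ$ of $\beta$. By base change and (N2), every test complex vanishes at the points with $(\zeta,0)\in B^\circ$ and $(z,\zeta,0)\notin\overline T$. This proves Step 2.

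**Step 3: the dimension bound.** Suppose $\Sigma(\mathcal F)$ has an essential component $\Gamma$ of dimension greater than $N$. By Lemma 2.4, $\omega_\varphi^{-1}\Gamma$ has positive dimension for a dense open set of pairs $(g,h)$ of cubic polynomials.

Fix such a pair over $k$. For general $\zeta$, the phase $\varphi+[\zeta,z]$ belongs to the same open set, and its section is $\omega_\varphi+\zeta$. By (2), the generic fibre of $\Sigma(\mathcal F\otimes\mathcal L(\varphi))\to V^\vee$ has positive dimension. This contradicts Step 2.

**Step 4: products.** A test complex for $\mathcal F\boxtimes\Lambda$ is a test complex for either factor, the remaining variables being parameters. So $\Sigma(\mathcal F\boxtimes\Lambda)\subset\Sigma(\mathcal F)\times\Sigma(\Lambda_{\mathbb A^1})$. By (N3) and (N2), $\Sigma(\Lambda_{\mathbb A^1})$ lies in the zero section. ∎

## 4. Weighted characteristic cycles

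Call a phase *constant* if $\pi=s$ and $g,h$ have coefficients in $\Omega$.

**Proposition 4.1.** *Let $\mathcal F\in D^b_c(M,\Lambda)$ be controlled by a closed set $\Sigma$ whose essential components have dimension at most $N$. There is a unique essential $N$-cycle $Z=Z_{a,b}(\mathcal F)$ on $\Sigma$, with coefficients in $\mathbb Z[1/p]$, such that*
$$\chi\big(\Psi(\mathcal F\otimes\mathcal L(\varphi))_z\big)=(Z\cdot\omega_\varphi)_z \tag{3}$$
*for every constant phase $\varphi$ and every isolated point $z$ of $\omega_\varphi^{-1}\Sigma$.*

*The cycle $Z$ is independent of $\Sigma$ and is $\mu_e$-invariant. Moreover, $Z_{a,b}(\mathcal F\boxtimes\Lambda_{\mathbb A^1})=-Z\times0$, whether $\mathbb A^1$ is attached to $X$ or to $Y$.*

*Proof.* Fix a chart $U$ and a space $J$ as in §2.3. For generic $\varphi$, the zero-cycle $\langle\Psi(\mathcal F\otimes\mathcal L(\varphi))\rangle$ is Galois invariant over $k(J)$. It is supported on the finite set $\omega_\varphi^{-1}\Sigma$. By Lemma 2.4, it equals $Z_{U,J}\cdot\omega_\varphi$ for a unique essential cycle $Z_{U,J}$. This cycle does not depend on $\Sigma$.

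**Formula (3) for every $\varphi_0\in J(\Omega)$.** Work in a neighbourhood of $z$ containing no other point of $\omega_{\varphi_0}^{-1}\Sigma$. Apply (N4) to $B=J_\Omega\times\mathbb A^1_s$ and the universal complex $\mathcal F\otimes\mathcal L(\varphi)$. The fibre $C$ of $B'\to B$ over $(\varphi_0,0)$ is connected, by Zariski's main theorem.

Let $C_1\subset C$ be an irreducible curve. Choose a divisorial valuation centred at its generic point. The completed valuation ring embeds in some $\Omega'[[\pi]]$, over which the universal $\varphi$ is a phase with section $\omega_{\varphi_0}$. Since $\Sigma$ controls $\mathcal F$, the nearby cycles for this valuation are supported at the constant point $z$.

Further specialization to any closed point of $C_1$ therefore preserves their Euler characteristic at $z$. By (N4) and connectedness, this Euler characteristic is the same for all places centred on $C$. We compute it at two such places.

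* Take the $s$-adic valuation, followed by a place of $\overline{\Omega(J)}$ centred at $\varphi_0$. By conservation of number, the result is $(Z_{U,J}\cdot\omega_{\varphi_0})_z$.
* First specialize $\varphi$ to $\varphi_0$ over $\Omega(s)$, and then take the $s$-adic valuation. The universal complex is ULA over $J_\Omega\times\mathbb G_m$, so the result is the left side of (3).

This proves (3) for $\varphi_0$.

**Gluing.** Suppose $U'\subset U$ and $J'\supset J$. Apply (3) for $(U',J')$ to the generic member of $J$. By Lemma 2.4, $Z_{U',J'}$ is the restriction of $Z_{U,J}$. So these cycles glue to a cycle $Z$. Every constant phase lies in some $J(\Omega)$, so (3) holds in general.

**Invariance.** An element of $\operatorname{Gal}(\Lambda'/\Lambda)$ raises $p$-th roots of unity to a power $c\in\mu_e\subset\mathbb F_p^\times$, and every $c\in\mu_e$ occurs. Conjugation by this element preserves ranks and sends $\mathcal L(\varphi)$ to $\mathcal L(c\varphi)$. It fixes $\mathcal F$, which is defined over $\Lambda$. Hence $Z\cdot\omega_\varphi=Z\cdot(c\,\omega_\varphi)$ for generic $\varphi$. By Lemma 2.4, $Z$ is invariant under $c$.

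**Products.** The cycle $Z_{a,b}(\mathcal F\boxtimes\Lambda)$ is supported on the set $\Sigma\times0$ of Proposition 3.1. Test it with the phase $\varphi+x^{p+1}/s^w$, where $\varphi$ is generic and $x$ is the new coordinate, of weight $w$. Intersection multiplicities are multiplied by $p$. By the Künneth formula and Lemma 2.1, Euler characteristics are multiplied by $-p$. The product formula follows. ∎

## 5. Proof of Theorem C(b)

By compatibility with closed immersions, it suffices to prove Theorem C for the projection $f:M=X\times Y\to Y$, with $X=\mathbb P^n$ and $n\ge1$. We keep this setting in §§5–6. Write covectors on $M$ as $(\xi,\eta)$. Then
$$S=q\big(SS(\mathcal F)\cap\{\xi=0\}\big).$$
Put $Z_{1,1}=CC(\mathcal F)$, and $Z_{a,b}=Z_{a,b}(\mathcal F)$ for $a>b$.

**Lemma 5.1.** *For $a>b$, the cycle $Z_{a,b}$ is supported on $T^*X\times S$.*

*Proof.* Let $\varphi$ be a constant phase, and let $z=(x,y)$ satisfy $dg(y)\notin S$. Near $(z,0)$, the map
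$$(g+\varepsilon h,\ \varepsilon):U\times\mathbb A^1\to\mathbb A^2$$
is transversal to the pull-back of $SS(\mathcal F)$. So the pull-back of $\mathcal F$ is ULA relative to it.

Substitute $\varepsilon=s^{a-b}$. Since $\varphi=(g+\varepsilon h)/s^a$, (N2) and (N3) give $\Psi(\mathcal F\otimes\mathcal L(\varphi))_z=0$. Now take $\varphi$ generic and use Lemma 2.4. ∎

Let $\lambda\in\mathbb G_m$ act by $\lambda(\xi,\eta)=(\lambda\xi,\eta)$. For an $N$-cycle $Z$, take the closure of the family $(\lambda Z)_\lambda$ in $T^*M\times\mathbb P^1$. Denote its fibres at $0$ and $\infty$ by $Z^0$ and $Z^\infty$.

Write $\equiv$ for equality modulo inessential components. Let $0^!$ be the Gysin map for $\xi=0$.

**Proposition 5.2.** *There are cycles $Z_i=Z_{a_i,b_i}$ for $0\le i\le r$, with $Z_0=CC(\mathcal F)$ and $a_i>b_i$ for $i>0$, such that*
$$Z_i^\infty\equiv Z_{i+1}^0\qquad(0\le i<r).$$
*The essential part $Z_*$ of $Z_r^\infty$ lies over a closed subset of $T^*Y$ of dimension at most $m$, and*
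$$q_*0^!Z_*=CC(Rf_*\mathcal F)$$
*as cycles.*

*Proof.* Cover $M$ by finitely many charts $U=\mathbb A^n\times Y_0$. On each, take independent generic cubic polynomials $g$ in the affine coordinates $y_j$ of $Y_0$, and $h$ in the $x_i$ and the $y_j^p$. These families are rich, and $d_Yh=0$. Work over a field $\Omega$ containing their coefficients.

**Choice of weights.** Apply (N4) to $\mathcal F\otimes\mathcal L(t_1g+t_2h)$ over the toric surface
$$B=\operatorname{Spec}\Omega[1/t_2,\ t_2/t_1].$$
We may take $B'$ to be a sequence of point blow-ups. Perform those at torus-fixed points first. This gives a toric surface $B''$ such that $B'\to B''$ is an isomorphism near the fixed points.

So places centred at the same fixed point of $B''$ give the same Euler characteristics. This property survives refinement of the fan. We can therefore use one fan for all the charts.

Describe the rays by the orders $(a,b)$ of $(1/t_1,1/t_2)$. In order of decreasing $b/a$, they are
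$$(a_0,b_0)=(1,1),\ \ (a_1,b_1),\ \dots,\ (a_{r+1},b_{r+1})=(1,0).$$

For the $i$-th ray, write $t_1=s^{-a_i}$ and $t_2=us^{-b_i}$. The $s$-adic valuation followed by $u\to0$ is centred at the fixed point between rays $i$ and $i+1$, if $i\le r$. Followed by $u\to\infty$, it is centred at the fixed point between rays $i-1$ and $i$, if $i\ge1$.

**Adjacent weights.** For $i\le r$, the $s$-adic nearby cycles have finite support and zero-cycle
$$Z_i\cdot(u\,d_Xh,\ dg)=(u^{-1}Z_i)\cdot\omega .$$
This is Proposition 4.1 for $i>0$, and Lemma 2.1 for $i=0$.

The generic section $\omega$ meets the limits of the supports in finite sets. So this zero-cycle specializes to $Z_i^\infty\cdot\omega$ as $u\to0$, and to $Z_i^0\cdot\omega$ as $u\to\infty$. Hence $Z_i^\infty\cdot\omega=Z_{i+1}^0\cdot\omega$ for $i<r$. Lemma 2.4 gives the first assertion.

**The last ray.** Put $\Phi=\Psi(\mathcal F\otimes\mathcal L(g/s))$. It is a complex on $X\times Y_0$ over $\Omega_1=\overline{k(J_Y)}$. By Lemma 2.2, applied to each $y_j$, it is supported on finitely many fibres $X\times\{y\}$. Let $\Phi_y$ be its restriction to such a fibre.

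The $s$-adic nearby cycles for the last ray are $\Phi\otimes\mathcal L(uh)$. Let $u\to\infty$, apply Lemma 2.1, and compare with ray $r$. We get
$$(Z_*)_g\cdot d_Xh=\Big(\sum_yCC(\Phi_y)\times\{y\}\Big)\cdot d_Xh .$$
As $h$ is generic over $\Omega_1$, Lemma 2.3 yields
$$(Z_*)_g=\sum_yCC(\Phi_y)\times\{y\}.$$

The right side lies over finitely many $y$. So every component $\Gamma$ of $Z_*$ has $\dim q(\Gamma)=m$. Thus $A=q_*0^!Z_*$ is well defined as an $m$-cycle. The index formula, proper base change and Lemma 2.1 give
$$A\cdot dg=\sum_y\chi(X,\Phi_y)[y]=\big\langle\Psi(Rf_*\mathcal F\otimes\mathcal L(g/s))\big\rangle=CC(Rf_*\mathcal F)\cdot dg .$$
By Lemma 2.3, $A=CC(Rf_*\mathcal F)$. ∎

*Proof of Theorem C(b).* A $\mu_e$-invariant $N$-cycle $Z$ on $T^*X\times S$ defines a class
$$\Pi(Z)=q_*0^!Z\in A^{\mu_e}_m(S)[1/p].$$
Its inessential part contributes zero, since it lies over an invariant closed set of dimension less than $m$.

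The cycle $Z_0^\infty$ is the specialization of $CC(\mathcal F)$ to the normal cone of $\xi=0$. It is supported on $T^*X\times S$. By the definition of the Gysin map, $\Pi(Z_0^\infty)=f_!CC(\mathcal F)$.

For $i\ge1$, the family $(\lambda Z_i)_\lambda$ lies in $T^*X\times S$ by Lemma 5.1. It is $\mu_e$-invariant by Proposition 4.1, with trivial action on $\lambda$. It is therefore an equivariant rational equivalence, and $\Pi(Z_i^0)=\Pi(Z_i^\infty)$. Proposition 5.2 now gives
$$f_!CC(\mathcal F)=\Pi(Z_0^\infty)=\dots=\Pi(Z_r^\infty)=CC(Rf_*\mathcal F).\qquad∎$$

## 6. Proof of Theorem C(a)

The cycles $Z_i$ may have denominators. We show that these do not affect the pushed-forward rational equivalences. The extra variable used for $p=2$ is borrowed from Beilinson's proof of the integrality of $CC$ in [S1, §5].

**Lemma 6.1.** *Let $V$ and $P$ be smooth affine $\Omega$-varieties, and let $Z$ be a cycle of dimension $\dim V$ on $T^*V\times P$ with rational coefficients. Suppose that $Z\cdot d_Vh$ and $(Z\times0)\cdot d_{V\times\mathbb A^1}h'$ are integral, for generic cubic polynomials $h$ on $V\times P$ and $h'$ on $V\times\mathbb A^1\times P$. Then $Z$ is integral.*

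*Proof.* Let $\Gamma$ be a component of $Z$. It suffices to find one transversal intersection point of $\Gamma$ with some $d_Vh$, or of $\Gamma\times0$ with some $d_{V\times\mathbb A^1}h'$. The incidence variety of Lemma 2.3 is then generically étale over the space of polynomials. So the coefficient of $\Gamma$ occurs in one of the two integral zero-cycles.

Choose a smooth point of $\Gamma$ and local coordinates. The tangent space of $\Gamma$ is a subspace $W\subset E\oplus E^\vee\oplus E'$, where $E$ and $E'$ are the tangent spaces of $V$ and $P$. The linearization of $\xi-d_Vh$ is
$$(v,\nu,v')\mapsto\nu-\Theta v-Cv'.$$
Here $C$ can be chosen arbitrarily. The Hessian $\Theta$ can be any symmetric form if $p$ is odd, and any alternating form if $p=2$.

Since $C$ is arbitrary, it suffices to make this map injective on $W\cap(E\oplus E^\vee)$. Enlarge that space to $W'\subset E\oplus E^\vee$ of dimension $\dim E$. Let $E_1$ be the image of $W'$ in $E$, and let $E_2\subset E$ be the annihilator of $W'\cap E^\vee$.

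These two spaces have equal dimension, and $W'$ defines a bilinear form $\beta$ on $E_1\times E_2$. We need $\Theta-\beta$ to be nondegenerate on $E_1\times E_2$.

Put $E_0=E_1\cap E_2$, and choose complements of $E_0$ in $E_1$ and $E_2$. All blocks of $\Theta$ on $E_1\times E_2$ other than $E_0\times E_0$ are unconstrained. Make the off-diagonal blocks of $\Theta-\beta$ zero, and make the block between the complements invertible. On $E_0\times E_0$, take $\Theta$ to be a general multiple of a nondegenerate form.

This is possible unless $p=2$ and $\dim E_0$ is odd. In that case pass to $\Gamma\times0$, which increases $\dim E_0$ by one. ∎

Let $T$ be a variety and $Z$ a cycle on $T\times T^*Y$ with rational coefficients. Call $Z$ *$Y$-integral* if $Z_g$ and $(Z\times0)_{g'}$ are integral, for generic cubic polynomials $g$ on $Y_0$ and $g'$ on $Y_0\times\mathbb A^1$, with $Y_0$ ranging over a fixed finite affine cover.

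These operations are flat pull-backs. So $Y$-integrality is preserved by the following operations in the factor $T$: closure, limits under a $\mathbb G_m$-action, proper push-forward, and proper intersection with an integral cycle when $T$ is smooth. Lemma 6.1 gives two further facts.

* **A $Y$-integral $m$-cycle on $T^*Y$ is integral.** Take $V=Y_0$ and $P$ a point.
* **The cycles $Z_{a,b}$ with $a>b$ are $Y$-integral.** Apply the lemma to $(Z_{a,b})_g$ and $(Z_{a,b}\times0)_{g'}$, with $V=\mathbb A^n\subset X$. Up to sign, the zero-cycles to be tested are given by (3) for $\mathcal F$ or for its products with one or two copies of $\Lambda_{\mathbb A^1}$. So they are integral.

**Lemma 6.2.** *Let $\mathcal A$ be an $(m+1)$-cycle on $S\times\mathbb P^1$ with rational coefficients. If its fibre $\mathcal A_\lambda$ is integral for general $\lambda$, then $\mathcal A_0$ and $\mathcal A_\infty$ are integral and have the same class in $A_m(S)$.*

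*Proof.* Discard the vertical components. Pull back by a power of the Frobenius map of $\mathbb P^1$ so large that all reduced components of the pull-back have geometrically reduced generic fibre. This leaves the fibre cycles at $0$ and $\infty$ unchanged. The coefficients of the new cycle occur in its general fibres, so they are integers. The new cycle is therefore an integral rational equivalence. ∎

*Proof of Theorem C(a).* Let $Q=\mathbb P(T^*X\oplus1)$ be the projective completion of $T^*X$, with boundary $\partial$. The group $H=\mathrm{PGL}_{n+1}\times\mathbb G_m$ has three orbits on $Q$: the zero section, $\partial$, and their complement.

By Chow's moving lemma, choose an integral cycle $D$ on $Q$ that is rationally equivalent to the zero section and meets each orbit properly. The zero section misses $\partial$. Hence
$$D\cdot\partial=\mathcal D_0-\mathcal D_\infty$$
for an integral cycle $\mathcal D$ on $\partial\times\mathbb P^1$ whose components dominate $\mathbb P^1$.

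Translate $D$ and $\mathcal D$ by a general element of $H$. Kleiman's dimension theorem [Fu, B.9.2] holds in every characteristic. Applied on each orbit, it makes the intersections below proper, both on total spaces and on the fibres at $0$ and $\infty$.

For the $N$-cycles $Z$ on $Q\times S$ that occur below, put
$$I(Z)=q_*\big(Z\cdot(D\times T^*Y)\big).$$
This is an $m$-cycle on $S$, to which inessential components contribute zero. If $Z$ is $Y$-integral, then $I(Z)$ is $Y$-integral, hence integral.

Suppose in addition that $Z$ lies in $\partial\times S$. Apply Lemma 6.2 to the family $q_*(Z\cdot\mathcal D_\lambda)$, with intersections taken in $\partial\times T^*Y$. Its general fibre is $Y$-integral, hence integral. So $I(Z)=0$ in $A_m(S)$.

Now let $1\le i\le r$, and close up the family $(\lambda Z_i)_\lambda$ in $Q\times S\times\mathbb P^1$. All its fibres are $Y$-integral. The fibres at $0$ and $\infty$ differ from the closures $\overline{Z_i^0}$ and $\overline{Z_i^\infty}$ by $Y$-integral cycles on $\partial\times S$. Intersect the family with $D$, push forward, and apply Lemma 6.2. With the previous paragraph, this gives
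$$I(\overline{Z_i^0})=I(\overline{Z_i^\infty})\quad\text{in }A_m(S).$$
By Proposition 5.2, it follows that $I(\overline{Z_0^\infty})=I(\overline{Z_*})$ in $A_m(S)$.

The cycle $Z_0^\infty$ is integral, so the left side represents $q_*0^!Z_0^\infty=f_!CC(\mathcal F)$ integrally. The right side agrees with $q_*0^!Z_*$ in $A_m(P)\otimes\mathbb Q$, where $P$ is the closure of the image of the support of $Z_*$. Since $\dim P\le m$, this is an equality of cycles. So the right side is $CC(Rf_*\mathcal F)$. ∎

## 7. Proofs of Theorems B and A

*Proof of Theorem B.* Let $i:X\to M$ be a closed immersion into a smooth variety. Saito defines $cc_X(\mathcal F)=\sum_j cc_j(\mathcal F)$ by expanding the class of the closure of $CC(i_*\mathcal F)$ in $\mathbb P(T^*M\oplus1)|_X$ in powers of the hyperplane class. The result is independent of $i$ [S1, Definition 6.7].

This projective bundle is the quotient of $(T^*M\oplus1)|_X\setminus0$ by $\mathbb G_m$. So the definition says equivalently that equivariant pull-back to the zero section gives
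$$0_M^!\,CC(i_*\mathcal F)=\sum_jcc_j(\mathcal F)\,t^j\ \in\ A_0^{\mathbb G_m}(X)=\bigoplus_jA_j(X)\,t^j .$$

The space $B\mu_e$ is approximated by the complement of the zero section in $\mathcal O(-e)$ over projective spaces. Restriction to $\mu_e$ therefore imposes exactly the relation $et=0$. Thus
$$A_0^{\mu_e}(X)=A^{(e)}_*X.$$

Embed $Y$ in a smooth variety $Y'$ and $X$ in $\mathbb P^n\times Y'$. Apply Theorem C to the projection to $Y'$. The set $S$ lies over $Y$. Pull back to the zero section, using that Gysin maps compose and commute with proper push-forward.

Part (a) gives the required equality in $A_0Y$. Part (b) gives it in $A_jY/e$ for $j>0$, because $p$ is invertible modulo $e$. ∎

*Proof of Theorem A.* Put $c(\mathcal F)=\sum_j(-1)^jcc_j(\mathcal F)$. For $X$ smooth of dimension $n$, the cycle $CC(\Lambda)$ is $(-1)^n$ times the zero section. Hence $c(\Lambda)=c(TX)\cap[X]$.

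**Quasi-projective varieties.** Let $U$ be quasi-projective and let $z:U\to Z$ be a map to a complete variety. There is a projective compactification $j:U\to\overline U$ to which $z$ extends as $\bar z$. Indeed, start with any projective compactification, and dominate the closure of the graph by a blow-up centred outside $U$ (Raynaud–Gruson).

Define the component of $\{\mathcal F\}$ in $Z$ to be $\bar z_*c(j_!\mathcal F)$. Any two choices of $\overline U$ are dominated by a third. So by Theorem B this component is independent of the choice. The components are compatible in $Z$.

For a morphism $U\to U'$ of quasi-projective varieties, choose $\overline U$ mapping to $\overline{U'}$. Theorem B then gives (1).

**Arbitrary varieties.** Partition $X$ into finitely many locally closed quasi-projective subvarieties $U$, and put
$$\{\mathcal F\}=\sum_U i_{U*}\{\mathcal F|_U\}.$$
By additivity and the quasi-projective case, this is unchanged under refinement. So it is well defined.

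For $f:X\to Y$, the group $K(X)$ is generated by extensions by zero from quasi-projective subvarieties that map into quasi-projective subvarieties of $Y$. Hence (1) holds in general. Property (3) is a special case.

**Normalization.** Let $X$ be smooth and complete. Theorem B applies to each map $\overline U\to X$ used above. Summing over the strata gives
$$\{X\}=c(\Lambda)=c(TX)\cap[X].$$
Now let $D=\bigcup D_i$ be a simple normal crossings divisor in $X$. Inclusion–exclusion and adjunction show that the component of $\{X\setminus D\}$ in $X$ is
$$c(TX)\prod_i\Big(1-\frac{D_i}{1+D_i}\Big)\cap[X]=c(\Omega^1_X(\log D)^\vee)\cap[X].$$
This is (2).

**Constructible functions.** Saito and Yatagawa prove that complexes with the same wild ramification have the same characteristic cycle [SY, Theorem 0.1]. The condition means that, on suitable strata, each inertia element of $p$-power order has fixed spaces of the same virtual dimension in the two complexes.

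Under the hypothesis of (4), these elements act trivially. So, after extension by zero from any stratum, $Rf_!\alpha$ and its rank function $f_*\alpha$ have the same characteristic cycle. Thus $\{Rf_!\alpha\}=\{f_*\alpha\}$, and (4) follows from (1). ∎

**Corollary 7.1.** *Let $f:X\to Y$ be a projective morphism of smooth connected varieties, with $d=\dim X-\dim Y\ge0$. Let $\eta$ be the generic point of $Y$. Then*
$$\chi_{\text{ét}}(X_{\bar\eta})\equiv\deg\big(c_d(TX)\cap[X_\eta]\big)\pmod{p-1},$$
*even when $X_{\bar\eta}$ is singular or nonreduced.*

*Proof.* Take $e=p-1$ and $\mathcal F=\Lambda$ in Theorem B, and compare the coefficients of $[Y]$. ∎

When $X_\eta$ is a geometrically integral curve, this is Tate's theorem that the genus change is a multiple of $(p-1)/2$ [Ta].
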